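\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\lx}{\lessapprox}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\allowdisplaybreaks

\begin{document}

\title[White noise for Schr\"odinger--Poisson and Hartree]{Invariance of white noise for the Schr\"odinger--Poisson and Hartree equations on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
White noise is known to be invariant for several completely integrable dispersive equations, and for the cubic Schr\"odinger equation with fourth-order dispersion. We prove its invariance for the Hartree equation on the circle, with any real even interaction whose Fourier coefficients are $O(k^{-2})$. This includes the \emph{Schr\"odinger--Poisson system}, attractive or repulsive, at any coupling strength. Solutions with mollified white noise data converge almost surely, at a polynomial rate on every bounded time interval, to a flow that does not depend on the mollifier. The problem is critical: the nonlinear part of the solution is no smoother than the data.

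The proof combines normal forms at many scales, a virial identity, and the conservation of mass and energy. It makes no use of integrability.
\end{abstract}

\maketitle

\section{Introduction}

The Hartree equation
\begin{align}\label{H}\tag{H}
i\partial_t u=-\partial_x^2u+\bigl(w*|u|^2\bigr)u
\end{align}
governs a field $u:\R\times\T\to\C$ that interacts with its own density through a pair potential $w(x)=\sum w_ke^{ikx}$. Here $\T=\R/2\pi\Z$ carries the measure $\frac{dx}{2\pi}$. We assume that
\begin{align}\label{w}
w_k=w_{-k}\in\R,\qquad w_0=0,\qtq{and}|w_k|\ls k^{-2},
\end{align}
with no restriction on sign or size. The choice $w_k=\pm k^{-2}$ gives the Schr\"odinger--Poisson system
\begin{align}\label{SP}\tag{SP}
i\partial_t u=-\partial_x^2u+Vu,\qquad -\partial_x^2V=\pm\Bigl(|u|^2-\int_\T|u|^2\Bigr),\qquad \int_\T V=0,
\end{align}
in its electrostatic and gravitational forms. Screened Coulomb potentials and all smooth potentials are also admitted. A nonzero $w_0$ would only rotate the phase at a rate proportional to the mass. Discarding it is the usual Wick renormalization, which is already built into \eqref{SP}.

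Since \eqref{H} is Hamiltonian and conserves $\int|u|^2$, it should preserve the law $\mu$ of white noise
\begin{align*}
\xi(x)=\sum_{n\in\Z}\xi_ne^{inx},
\end{align*}
where the $\xi_n$ are independent standard complex Gaussians. The difficulty is to construct a flow. White noise lies in $H^s(\T)$ only for $s<-\frac12$, and every Fourier coefficient of $|\xi|^2$ is a divergent series.

For the Korteweg--de Vries equation, invariance of white noise was proved by Quastel and Valk\'o \cite{QV}; see also \cite{Oh} and, on the line, \cite{KMV}. Schr\"odinger equations have been more resistant. The Wick-ordered cubic NLS can be solved for data with Fourier coefficients in $\ell^p$, $p<\infty$ \cite{Christ,GH,OW}, and for certain Gaussian data below $L^2$ \cite{CO}. White noise escapes these results. It is a weak limit of invariant measures \cite{OQV}, but it is critical for the probabilistic scaling of Deng, Nahmod, and Yue \cite{DNY22,DNY24}. Oh, Tzvetkov, and Wang \cite{OTW} constructed the white noise dynamics when the dispersion is of fourth order.

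Very recently, Deya \cite{Deya} treated the defocusing cubic NLS itself. He showed that its Galerkin approximations converge in mean square, without a rate, to a flow that preserves $\mu$. The proof builds Birkhoff coordinates from the Zakharov--Shabat operator, and so depends on complete integrability.

In this paper we ask whether a cubic Schr\"odinger equation with the usual dispersion can have white noise dynamics when no such structure is available. As far as we know, this was open for \eqref{SP}, and even for \eqref{H} with a smooth potential. Gibbs measures for Hartree equations are treated in \cite{B97,DNY21}; in one dimension they are a full derivative smoother than $\mu$.

One might hope that the decay of $w_k$ makes the problem subcritical. It does not. If $u=\sum u_ne^{inx}$, then $b_n=e^{in^2t}u_n$ satisfies
\begin{align}\label{b}
i\partial_tb_n=\sum_{k,\ell}w_k\,e^{-2ik\ell t}\,b_{n+\ell}\,\overline{b_{n+\ell-k}}\,b_{n-k}.
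\end{align}
Both this system and $\mu$ are invariant under translation in $n$. Thus the nonlinearity is equally strong at all frequencies. Moreover, the coefficients do not decay in $|\ell|$, which we call the \emph{range} of the interaction.

As in \cite{OTW}, solutions will be defined as limits of smooth solutions. Given a Schwartz function $\psi$ on $\R$ with $\psi(0)=1$, let $u^N$ be the global smooth solution of \eqref{H} with
\begin{align}\label{data}
u^N(0,x)=\sum_{n}\psi\bigl(\tfrac nN\bigr)\xi_ne^{inx},\qquad N=1,2,\dots
\end{align}

\begin{theorem}\label{T:main}
Assume \eqref{w}. There are measurable maps $\Phi(t)$, $t\in\R$, defined $\mu$-almost everywhere, with the following properties.
\begin{enumerate}
\item For every $\psi$ as above, every $s<-\frac12$, and every $T>0$, almost surely
\begin{align}\label{conv}
\sup_{|t|\leq T}\bigl\|u^N(t)-\Phi(t)\xi\bigr\|_{H^s}=O(N^{-c})\qtq{as}N\to\infty,
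\end{align}
where $c=c(s)>0$. In particular, $t\mapsto\Phi(t)\xi$ is continuous in $H^s$.
\item Each $\Phi(t)$ preserves $\mu$. For all $t,t'\in\R$ we have $\Phi(t+t')=\Phi(t)\circ\Phi(t')$ almost everywhere.
\end{enumerate}
\end{theorem}

Rescaling $w$ covers noise of any variance. The theorem does not include the local cubic equation, for which $w_k$ is constant, and it makes no claim of uniqueness among distributional solutions.

Our second result shows that the nonlinearity survives the limit and that there is no nonlinear smoothing.

\begin{theorem}\label{T:rough}
Assume \eqref{w} and $w\neq0$. There are $c,t_0>0$ such that for each $0<|t|<t_0$, the solution $u(t)=\Phi(t)\xi$ almost surely satisfies
\begin{align*}
\lim_{R\to\infty}\frac1{2R}\sum_{|n|\leq R}\bigl|u_n(t)-e^{-in^2t}\xi_n\bigr|^2\geq c|t|.
\end{align*}
Consequently, $u(t)-e^{it\partial_x^2}\xi\notin H^{-1/2}(\T)$.
\end{theorem}

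\subsection{Outline of the proof}
We regard \eqref{b} as an infinite lattice system. Among $N$ sites, the largest $|\xi_n|^2$ is about $\log N$. If errors are amplified by only $e^{o(\log N)}$, then approximations that are accurate to a power of $N$ will converge. This principle goes back to Lanford, Lebowitz, and Lieb \cite{LLL}. It was used for NLS in infinite volume by Bourgain \cite{B00}, and for a critical Gibbs problem on the ball by Bourgain and Bulut \cite{BB}; see also \cite{BCST}. For interactions of range $\La$, however, a direct Gronwall argument gives the amplification $e^{C\La}$.

Our remedy rests on the observation that distant frequencies act on a given mode almost as a multiplication operator, and multiplication operators commute. Lemma~\ref{L:comm} makes this quantitative. In Section~\ref{S:NF} we use it to reduce the range from $\La^{1+\theta}$ to $\La$ by one change of variables. The remainder is quadratic in the fluctuations of the local density. Lie transforms and Cauchy estimates are standard in Birkhoff normal form theory \cite{BG}. Iterated normal forms were applied to rough solutions of NLS in \cite{GKO,OW}, and an induction downward in the modulation appears in \cite[Part~VI]{Deya}.

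In Section~\ref{S:stab} we iterate until the range is $(\log N)^{5/4}$. The same commutation shows that the resulting system has growth rate $o(\log N)$. This gives stability around any trajectory whose density has square-root cancellation.

The law of \eqref{data} is not invariant, so we must find such a trajectory by other means. Section~\ref{S:model} constructs an approximate solution that has exactly this law at all times. In Section~\ref{S:conv} we show that $u^N$ follows it and deduce Theorem~\ref{T:main}. Interactions of range near $N$ feel the shape of the mollifier, and we control them by a virial identity. Theorem~\ref{T:rough} is proved in Appendix~\ref{S:A}.

\section{Preliminaries}

The map $u_n(t)\mapsto\overline{u_n(-t)}$ preserves \eqref{H} and $\mu$, so we work on a fixed interval $[0,T]$. The integer $N$ is always taken sufficiently large. We identify functions on $\T$ with their sequences of Fourier coefficients.

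An \emph{$N$-profile} is a sequence $\varphi:\Z\to\C$ such that
\begin{align}\label{profile}
|\varphi_n|\ls\langle n/N\rangle^{-4},\qquad|\varphi_{n+1}-\varphi_n|\ls N^{-1},\qquad|\varphi_0-1|\ls N^{-1}.
\end{align}
Examples are $\varphi_n=\psi(n/N')$ with $N\leq N'\leq2N$. We fix one such profile.

Constants implicit in $\ls$ may depend on $w$, on $T$, and on the constants in \eqref{profile}. They never depend on $N$ or on the indices $j,k,n$. The notation $A\lx B$ means $A\leq N^{o(1)}B$, with the same uniformity. We write $\nabla$ for the forward difference on $\Z$.

We use the parameters $\theta=10^{-3}$, $\eps=1-\theta$, and
\begin{align*}
W=\bigl\lceil(\log N)^{5/4}\bigr\rceil,\quad M=W^{9/10},\quad\La_j=W^{(1+\theta)^j},\quad r_j=(M/\La_j)^{1/2}\quad(j\geq-1).
\end{align*}
Then $e^{-cM}$ is smaller than any power of $N$. For $j\geq0$,
\begin{align}\label{r}
r_j\leq\La_j^{-1/20}\qtq{and}r_{j-1}=r_j\La_{j-1}^{\theta/2}\leq\La_j^{-1/25}.
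\end{align}
Let $m$ be the largest index with $\La_m\leq N^{1/20}$, and let $J$ be the smallest with $\La_J\geq N^4$. Thus $\La_m^{1+\theta}>N^{1/20}$, $\La_J\leq N^5$, and $J-m\ls1$.

For bounded sequences we use the norm
\begin{align*}
\|u\|:=\sup_{a\in\Z}\Bigl(\frac1W\sum_{a\leq n<a+W}|u_n|^2\Bigr)^{1/2},
\end{align*}
which satisfies $\|u\|\leq\|u\|_{\ell^\infty}\leq W^{1/2}\|u\|$. For any interval $I\subset\Z$,
\begin{align}\label{CS}
\sum_{q\in I}|u_q||v_{q-k}|\leq(|I|+W)\|u\|\|v\|.
\end{align}

To have Cauchy estimates at our disposal, we treat $u$ and $\overline u$ as independent. Let $\X$ be the complex Banach space of pairs $u=(u^+,u^-)$, with norm $\|u\|=\max\|u^\pm\|$. A point is \emph{real} if $u^-=\overline{u^+}$, and we then identify it with $u^+$. It is \emph{bounded} if $\|u\|\ls1$. Let $\X^2\subset\X$ be the space of points for which $\langle n\rangle^2u^\pm_n\in\ell^\infty$. A \emph{path} is a $C^1$ curve of real points in $\X$ that takes values in $\X^2$.

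\subsection{Interactions of finite range}
For finitely supported $f:\Z\to\C$, define the localized densities
\begin{align*}
\rho_k^f(n):=\sum_qf(q-n)\gamma_k(q),\qtq{where}\gamma_k(q):=u^+_qu^-_{q-k}.
\end{align*}
Suppose that $f$ is real and that $a_0=0$, $a_{-k}=-\overline{a_k}$, $|a_k|\ls k^{-2}$. Put $\alpha_k(n)=a_k\rho_k^f(n)$ and define the cubic vector field $Z=Z[a,f]$ on $\X$ by
\begin{align*}
Z(u)=(Au^+,-A^{\mathsf T}u^-),\qtq{where}A_{n,n-k}=\alpha_k(n).
\end{align*}
The norms of $A$ and $A^{\mathsf T}$ are at most $\sum_k\sup_n|\alpha_k(n)|$. At real points $\overline{\rho^f_k(n)}=\rho^f_{-k}(n-k)$, so $A$ is skew-adjoint and the flow of $Z$ preserves real points.

Each monomial in $Z^\pm_n$ contains a factor whose index is within a fixed distance of $n$. Hence $\|Z(u)\|_{\X^2}\leq C(f,N)\|u\|^2\|u\|_{\X^2}$, and the flow of $Z$ preserves $\X^2$ for as long as it exists in $\X$.

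Fix a smooth even function $\chi:\R\to[0,1]$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Set
\begin{align*}
f_j(\ell)=\chi(\ell/\La_j),\quad X_j=Z[-iw,f_j],\quad(Lu)_n^\pm=\mp in^2u_n^\pm,\quad F_j=L+X_j.
\end{align*}
On $\ell^2$ we may also take $f\equiv1$. Calling this field $X_\infty$, we can write \eqref{H} as $\partial_tu=Lu+X_\infty(u)$.

Equation \eqref{H} is locally well-posed in $H^2$ by Picard iteration, and conserves
\begin{align}\label{cons}
\sum_n|u_n|^2\qtq{and}\sum_nn^2|u_n|^2+\tfrac12\sum_kw_k\Bigl|\sum_q\gamma_k(q)\Bigr|^2.
\end{align}
Since $\|X_\infty(u)\|_{H^2}\ls\|u\|_{L^2}^2\|u\|_{H^2}$, these solutions are global. They are paths.

Let $Z'=Z[a',f']$ have coefficients $\alpha'$. Differentiating $\gamma_k$ along $Z'$ and shifting the index of summation gives the basic identity
\begin{align}\label{Drho}
D\rho^f_k(n)\cdot Z'=\sum_{k'}\sum_qh_{k'}(q)\,\gamma_{k-k'}(q),
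\end{align}
where
\begin{equation}\label{h}
\begin{aligned}
h_{k'}(q)&=\bigl[f(q+k'-n)-f(q-n)\bigr]\alpha'_{k'}(q+k')\\
&\quad+f(q-n)\bigl[\alpha'_{k'}(q+k')-\alpha'_{k'}(q+k'-k)\bigr].
\end{aligned}
\end{equation}
Both terms contain a difference; this is the source of all our gains.

Along $L$, the derivative of $\gamma_k(q)$ is $-i(2kq-k^2)\gamma_k(q)$. Fix $t,n,k$ and set $f^s(\ell)=f(\ell)e^{-i(t-s)(2k(n+\ell)-k^2)}$. If $\partial_tz=Lz+E$, it follows that
\begin{align}\label{transport}
\rho_k^f(n)[z(t)]=\rho_k^{f^{t_0}}(n)[z(t_0)]+\int_{t_0}^tD\rho_k^{f^s}(n)[z(s)]\cdot E(s)\,ds.
\end{align}
The first term on the right is the density of the free evolution of $z(t_0)$. If $f=f_j$, $k\neq0$, and $\tau\geq\max\{|t-s|,\La_j^{-1}\}$, then
\begin{align}\label{fs}
|f^s(\ell+k')-f^s(\ell)|\ls\min\{1,|kk'|\tau\}\leq(|kk'|\tau)^\eps.
\end{align}

\subsection{Fluctuations of the density}
For $\La\geq W$, define
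\begin{align*}
\Delta^k_\La(u):=\frac1\La\sup_{|I|\leq\La}\Bigl|\sum_{q\in I}\bigl(\gamma_k(q)-\mathbf 1_{k=0}|\varphi_q|^2\bigr)\Bigr|,
\end{align*}
the supremum being over intervals, and put
\begin{align*}
\Delta_\La:=\sup_k\Delta_\La^k,\qquad\Gamma_\La:=\sum_{k\neq0}|k|^{-1-\theta}\Delta_\La^k\ls\Delta_\La.
\end{align*}
By subdividing intervals and using \eqref{CS}, we see that bounded points obey
\begin{align}\label{Delta}
\Delta^k_{\La'}(u)\ls\Delta^k_\La(u)\ls1\quad(\La'\geq\La)\qtq{and}|\Delta_\La^k(u)-\Delta_\La^k(v)|\ls\|u-v\|.
\end{align}
We call a real point $u$ \emph{good} if
\begin{align}\label{good}
\Delta_\La(u)\leq(M/\La)^{1/2}\qtq{for all}\La\geq W.
\end{align}
Good points are bounded, as one sees by taking $k=0$ and $\La=W$.

Summation by parts on consecutive blocks of $\lfloor\La\rfloor$ sites yields
\begin{align}\label{Abel}
\Bigl|\sum_qh(q)\bigl(\gamma_k(q)-\mathbf 1_{k=0}|\varphi_q|^2\bigr)\Bigr|\ls\bigl(\|h\|_{\ell^1}+\La\|\nabla h\|_{\ell^1}\bigr)\Delta^k_\La.
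\end{align}
We say that $f$ has \emph{size $K$ at scale $\La$} if $\|\nabla^if\|_{\ell^1}\ls K\La^{-i}$ for $0\leq i\leq3$. For such $f$, \eqref{Abel} implies
\begin{align}\label{rho}
\sup_n|\nabla^i\rho_k^f(n)|\ls K\La^{-i}\Delta^k_\La\qtq{for}k\neq0\qtq{and}0\leq i\leq2.
\end{align}

We write $[Z,Z']=DZ'\cdot Z-DZ\cdot Z'$ and $\eta_\La=\min\{1,\La/N\}^\eps$.

\begin{lemma}[Almost commutation]\label{L:comm}
Let $Z=Z[a,f]$ and $Z'=Z[a',f']$, where $f$ and $f'$ have sizes $K$ and $K'$ at scale $\La\geq W$. At bounded points, and for $k\neq0$,
\begin{align}
|D\rho_k^f(n)\cdot Z'|&\ls|k|^\eps KK'\La^{-\eps}\,\Gamma_\La(\Delta_\La+\eta_\La),\label{comm1}\\
\|[Z,Z']\|&\ls KK'\La^{-\eps}\,\Gamma_\La(\Delta_\La+\eta_\La).\label{comm2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{rho} and the hypothesis on $f$, a difference of step $p$ in \eqref{h} gains the factor $\min\{1,|p|/\La\}\leq(|p|/\La)^\eps$. This remains true after one application of $\nabla$. Therefore
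\begin{align}\label{hbound}
\|h_{k'}\|_{\ell^1}+\La\|\nabla h_{k'}\|_{\ell^1}\ls|k|^\eps KK'\La^{-\eps}\,|k'|^{-1-\theta}\Delta_\La^{k'}.
\end{align}
Inserting this in \eqref{Drho} and using \eqref{Abel}, we obtain an acceptable contribution, together with one extra term from $k'=k$:
\begin{align*}
\sum_qh_k(q)|\varphi_q|^2=\sum_qf(q-n)\alpha'_k(q)\bigl(|\varphi_{q-k}|^2-|\varphi_q|^2\bigr).
\end{align*}
The left side is $O(|k|^\eps KK'\La^{-\eps}\Gamma_\La)$ by \eqref{hbound}. The right side is $O(KK'N^{-\eps}\Gamma_\La)$ by \eqref{profile} and \eqref{rho}. Taking the better bound proves \eqref{comm1}.

The first component of $[Z,Z']$ is $Bu^+$ and the second is $-B^{\mathsf T}u^-$, where
\begin{align*}
B=DA'\cdot Z-DA\cdot Z'+(A'A-AA').
\end{align*}
The first two terms are controlled by \eqref{comm1}, because $\sum|k|^{\eps-2}<\infty$. The pair $(k,k')$ contributes
\begin{align*}
\alpha'_{k'}(n)\bigl[\alpha_k(n-k')-\alpha_k(n)\bigr]-\alpha_k(n)\bigl[\alpha'_{k'}(n-k)-\alpha'_{k'}(n)\bigr]
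\end{align*}
to the entry $(n,n-k-k')$ of $A'A-AA'$. By \eqref{rho}, the suprema of these contributions sum to $O(KK'\La^{-\eps}\Gamma_\La^2)$. This proves \eqref{comm2}.
\end{proof}

\section{Reduction of the Interaction Range}\label{S:NF}

For $0\leq j<J$, define
\begin{align*}
Y_j=Z[a,g_j]\qtq{with}a_k=-\frac{w_k}{2k}\qtq{and}g_j(\ell)=\frac{f_{j+1}(\ell)-f_j(\ell)}{\ell}.
\end{align*}
The function $g_j$ is supported where $\La_j\leq|\ell|\leq2\La_{j+1}$ and satisfies $|\nabla^ig_j|\ls|\ell|^{-1-i}$. So it has size $\log\La_j$ at scale $\La_j$. Bracketing with $L$ multiplies the monomial $u^+_{n+\ell}u^-_{n+\ell-k}u^+_{n-k}$ in the $n$th entry of the first component by $-2ik\ell$, and acts in the conjugate way on the second component. Hence
\begin{align}\label{homol}
[L,Y_j]=X_j-X_{j+1}.
\end{align}
Let $\Psi_j^s$ be the flow of $Y_j$, and write $\Psi_j=\Psi_j^1$. We abbreviate
\begin{align*}
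\Gamma_j^*=\Gamma_{\La_j}+\La_j^{-1/2}\qtq{and}\Delta_j^*=\Delta_{\La_j}+\La_j^{-1/2}.
\end{align*}

\begin{proposition}[One normal form step]\label{P:NF}
Let $u\in\X$ be bounded, with $\Gamma_{\La_j}(u)\leq\La_j^{-\theta}$. Then $\Psi_j^{\pm1}$ are defined and holomorphic near $u$, and
\begin{align}\label{Psi}
\|\Psi_j^{\pm1}u-u\|\ls\Gamma_j^*(u)\log\La_j,\qquad\|D\Psi_j^{\pm1}(u)\|\ls\log\La_j.
\end{align}
There is a map $R_j$, holomorphic near all such points, for which
\begin{align}\label{R}
\|R_j(u)\|\ls\La_j^{3\theta}\,\Gamma_j^*(u)\bigl(\Delta_j^*(u)+\eta_{\La_j}\bigr)
\end{align}
and, when $u\in\X^2$,
\begin{align}\label{conj}
D\Psi_j(u)F_{j+1}(u)=F_j(\Psi_ju)+R_j(u).
\end{align}
\end{proposition}

\begin{proof}
Write $\La=\La_j$ and $u_s=\Psi^s_ju$. We begin under the weaker assumption $\Gamma_\La(u)\leq\La^{-\theta/2}$. Consider
\begin{align*}
S(s)=\sum_k|a_k|\sup_n\bigl|\rho_k^{g_j}(n)[u_s]\bigr|,\qtq{so that}\|Y_j(u_s)\|\leq S(s)\|u_s\|.
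\end{align*}
By \eqref{rho}, $S(0)\ls\Gamma_\La(u)\log\La$. While $|s|\leq1$ and $\|u_s-u\|\leq1$, estimates \eqref{comm1} and \eqref{Delta} give
\begin{align*}
S(s)\leq S(0)+C\La^{-\eps}\log^2\La\ls\Gamma_j^*(u)\log\La=o(1).
\end{align*}
By continuity, the flow exists for $|s|\leq1$ and
\begin{align}\label{disp}
\|u_s-u\|\ls\Gamma^*_j(u)\log\La.
\end{align}
It is holomorphic in $u$ because $Y_j$ is a polynomial.

Next suppose $\Gamma_\La(u)\leq\La^{-3\theta/4}$. By \eqref{Delta} and \eqref{disp}, the ball of radius $\La^{-3\theta/4}$ about $u$ is displaced by $O(\La^{-3\theta/4}\log\La)$. Cauchy's estimate gives
\begin{align}\label{DPsi}
\|D\Psi_j^s(u)\|\ls\log\La\qtq{for}|s|\leq1.
\end{align}
This proves \eqref{Psi}. Under the hypothesis of the proposition, \eqref{disp} shows that \eqref{DPsi} holds at each of the points $u_s$ as well.

Let $X^s=(1-s)X_{j+1}+sX_j$ and, for $u\in\X^2$, set
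\begin{align*}
E(s)=D\Psi_j^s(u)F_{j+1}(u)-(L+X^s)(u_s).
\end{align*}
Then $E(0)=0$, and \eqref{homol} gives $E'=DY_j(u_s)E+[X^s,Y_j](u_s)$. Thus \eqref{conj} holds with
\begin{align*}
R_j(u)=\int_0^1D\Psi_j^{1-s}(u_s)\,[X^s,Y_j](u_s)\,ds.
\end{align*}
Both $f_j$ and $f_{j+1}$ have size $\La^{1+\theta}$ at scale $\La$. By \eqref{Delta} and \eqref{disp}, we have $\Gamma_\La(u_s)\ls\Gamma_j^*(u)\log\La$ and $\Delta_\La(u_s)\ls\Delta_j^*(u)\log\La$. Now \eqref{comm2} and \eqref{DPsi} yield \eqref{R}, since $\La^{1+\theta-\eps}\log^4\La\ls\La^{3\theta}$.
\end{proof}

\section{Stability in \texorpdfstring{$\X$}{X}}\label{S:stab}

In this section we show that the system of range $\La_m$ amplifies errors by less than any power of $N$.

\begin{proposition}[Stability of good paths]\label{P:stab}
Let $u$ and $v$ be paths on $[0,T']\subset[0,T]$. Suppose that $u(t)$ is good and $\|v(t)-u(t)\|\leq r_{m-1}$ for every $t$. Then
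\begin{align*}
\sup_{[0,T']}\|v-u\|\lx\|v(0)-u(0)\|+\int_0^{T'}\bigl(\|\partial_tu-F_m(u)\|+\|\partial_tv-F_m(v)\|\bigr)\,dt.
\end{align*}
\end{proposition}

We first treat the range $\La_0=W$, and then reduce the proposition to that case.

\subsection{Interactions of Logarithmic Range}
The field $X_0$ has Lipschitz constant of order $W$, which exceeds $\log N$. We do better by using the fact that densities evolve almost freely over short times.

\begin{lemma}\label{L:short}
Let $z,\tilde z$ be bounded paths on $[0,T']$ such that
\begin{align*}
\partial_tz=F_0(z)+G+e\qtq{and}\partial_t\tilde z=F_0(\tilde z)+\tilde G+\tilde e,
\end{align*}
where $\|G\|\leq1$ and $\|G-\tilde G\|\leq\|z-\tilde z\|$ at all times. Then
\begin{align*}
\sup_{[0,T']}\|z-\tilde z\|\lx\|z(0)-\tilde z(0)\|+\mathcal E,\qtq{where}\mathcal E=\int_0^{T'}\bigl(\|e\|+\|\tilde e\|\bigr)\,dt.
\end{align*}
\end{lemma}

\begin{proof}
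Let $\delta=z-\tilde z$ and $\tau=W^{-3/4}$. We work on a subinterval $[t_0,t_1]$ of length at most $\tau$, and denote by $\delta^*$ the supremum of $\|\delta\|$ there.

We first compare the densities. By \eqref{CS}, the coefficients $\alpha$ of $X_0$ at bounded points obey
\begin{align*}
|\alpha_{k'}(q)|\ls|k'|^{-2}W\qtq{and}|\alpha_{k'}(q)-\alpha_{k'}(q-k)|\ls|k'|^{-2}W(|k|/W)^\eps.
\end{align*}
Take $f=f_0^s$ and $Z'=X_0$ in \eqref{h}. Then $h_{k'}$ is supported in two intervals of length $O(W)$, and \eqref{fs} gives $|h_{k'}|\ls|k'|^{-2}W(|kk'|\tau)^\eps$. The difference between the values of $h_{k'}$ at $z$ and $\tilde z$ obeys the same bound with an extra factor $\|\delta\|$. So \eqref{Drho}, \eqref{transport}, and \eqref{CS} yield
\begin{align*}
\bigl|\rho_k^{f_0}(n)[z]-\rho_k^{f_0}(n)[\tilde z]\bigr|\ls W\bigl(\|\delta(t_0)\|+\mathcal E\bigr)+\tau W\bigl(W(|k|\tau)^\eps+1\bigr)\delta^*.
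\end{align*}
If $A$ and $\tilde A$ are the matrices of $X_0$ at $z$ and $\tilde z$, it follows that
\begin{align}\label{dA}
\|(A-\tilde A)\tilde z\|\ls W\bigl(\|\delta(t_0)\|+\mathcal E\bigr)+\bigl(\tau^{1+\eps}W^2+\tau W\bigr)\delta^*.
\end{align}

Next we use the equation
\begin{align*}
\partial_t\delta=(L+A)\delta+(A-\tilde A)\tilde z+(G-\tilde G)+(e-\tilde e).
\end{align*}
Let $\zeta:\Z\to[0,1]$ equal $1$ on a given interval of length $W$, with support in an interval of length $3W$ and $|\nabla\zeta|\ls W^{-1}$. Then
\begin{align*}
\|(\zeta A-A\zeta)\delta\|_{\ell^2}\ls\sum_{k\neq0}k^{-2}W(|k|/W)^\eps\,W^{1/2}\|\delta\|\ls W^{\frac12+\theta}\|\delta\|.
\end{align*}
As $L+A$ is skew-symmetric, it does not contribute to the growth of $\|\zeta\delta\|_{\ell^2}$. Integrating in time, using \eqref{dA}, and taking the supremum over $\zeta$, we get
\begin{align*}
\delta^*\ls\tau W\bigl(\|\delta(t_0)\|+\mathcal E\bigr)+\bigl(\tau W^\theta+\tau^{2+\eps}W^2+\tau^2W\bigr)\delta^*.
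\end{align*}
The coefficient of $\delta^*$ is $O(W^{-1/5})$, so $\delta^*\leq W(\|\delta(t_0)\|+\mathcal E)$. Iteration over $[0,T']$ produces the factor
\begin{equation*}
(W+1)^{1+TW^{3/4}}=\exp\bigl(O((\log N)^{15/16}\log\log N)\bigr)=N^{o(1)}.\qedhere
\end{equation*}
\end{proof}

\subsection{Interactions of Polynomial Range}

\begin{proof}[Proof of Proposition~\ref{P:stab}]
Fix $t$. For $-1\leq j<m$, let $B_j$ and $2B_j$ be the closed balls in $\X$ with center $u(t)$ and radii $r_j$ and $2r_j$.

Let $0\leq j<m$. By \eqref{good}, \eqref{Delta}, and \eqref{r}, we have $\Delta_{\La_j}\ls\La_j^{-1/25}$ on $B_{j-1}$, so Proposition~\ref{P:NF} applies there. In particular, $\Psi_j^{\pm1}$ have Lipschitz constant at most $C\log\La_j$ on this ball. On the smaller ball $2B_j$ we have $\Gamma_j^*+\Delta_j^*+\eta_{\La_j}\ls r_j$. Since $r_j\log\La_j=o(r_{j-1})$, we deduce that
\begin{align}\label{nest}
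\Psi_j(2B_j)\subset B_{j-1}\qtq{and}\sup_{2B_j}\|R_j\|\ls\La_j^{3\theta}r_j^2.
\end{align}
Also $j\ls\log\log\La_j$, and therefore
\begin{align}\label{prod}
\prod_{0\leq i\leq j}C\log\La_i\leq\exp\bigl(C'(\log\log\La_j)^2\bigr)\leq\min\{\La_j^\theta,N^{o(1)}\}.
\end{align}

By \eqref{nest}, the map $\Pi_j=\Psi_0\circ\dots\circ\Psi_{j-1}$ is defined on $B_{j-1}$; here $\Pi_0$ is the identity. The function
\begin{align*}
Q_j(p)=D\Pi_j(\Psi_jp)\,R_j(p)
\end{align*}
is holomorphic and $O(\La_j^{4\theta}r_j^2)$ on $2B_j$. By Cauchy's estimate, its Lipschitz constant on $B_j$ is $O(\La_j^{4\theta}r_j)$.

Put $v^{(m)}=v$ and $v^{(j)}=\Psi_jv^{(j+1)}$, and define $u^{(j)}$ in the same way. These are paths, and $u^{(j)}(t),v^{(j)}(t)\in B_{j-1}$. Repeated use of \eqref{conj} gives
\begin{align*}
\partial_tv^{(0)}=F_0(v^{(0)})+\sum_{0\leq j<m}Q_j(v^{(j+1)})+D\Pi_m(v)\bigl(\partial_tv-F_m(v)\bigr),
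\end{align*}
and likewise for $u$. Applying the inverse maps and \eqref{prod}, we find
\begin{align}\label{back}
\|v^{(j+1)}-u^{(j+1)}\|\leq\min\{\La_j^\theta,N^{o(1)}\}\,\|v^{(0)}-u^{(0)}\|.
\end{align}
By \eqref{r}, $\sum_j\La_j^{5\theta}r_j=o(1)$. Hence the two sums $\sum Q_j$ satisfy the hypotheses on $G$ and $\tilde G$ in Lemma~\ref{L:short}. The proposition follows from that lemma, \eqref{back}, and the bound $\|D\Pi_m\|\lx1$ on $B_{m-1}$.
\end{proof}

\section{A Stationary Approximate Solution}\label{S:model}

In this section $\La=\La_m$. Let $X^\flat$ be the field obtained from $X_m$ by discarding the terms with $|k|>\La^2$. Define
\begin{align*}
\sigma_n=\begin{cases}1,&|n|\leq N^{1/2},\\|\varphi_n|^{1/2},&N^{1/2}<|n|\leq N^2,\\0,&|n|>N^2,\end{cases}
\end{align*}
and let $y$ solve
\begin{align}\label{model}
\partial_ty=Ly+\sigma X^\flat(\sigma y),\qquad y(0)=\xi.
\end{align}
The modes $|n|>N^2$ rotate freely. The others form a finite-dimensional system with the real Hamiltonian
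\begin{align*}
\sum_{|n|\leq N^2}n^2|y_n|^2+\frac12\sum_{n,\ell}\sum_{|k|\leq\La^2}w_kf_m(\ell)\,(\sigma y)_{n+\ell}\,\overline{(\sigma y)_{n+\ell-k}}\,(\sigma y)_{n-k}\,\overline{(\sigma y)_n}.
\end{align*}
This system conserves $\sum_{|n|\leq N^2}|y_n|^2$ and Lebesgue measure. Thus \eqref{model} defines a global flow that preserves $\mu$, and $\varphi y(t)$ has the law of $\varphi\xi$ for every $t$. The weights $\sigma$ are chosen so that $\varphi y$ nearly follows $F_m$.

\begin{proposition}\label{P:model}
Outside an event of probability at most $N^{-10}$, the following hold for all $t\in[0,T]$. First,
\begin{align}\label{sup}
|y_n(t)|^2\leq M\max\{1,|n|/N^2\}\qtq{for all}n\in\Z.
\end{align}
Second, $u=\varphi y$ is a path, $u(t)$ is good, and $\|\partial_tu-F_m(u)\|\ls\La^{-1}$.
\end{proposition}

\begin{proof}
For the modes $|n|>N^2$, \eqref{sup} fails with probability $O(N^2e^{-M})$. When \eqref{sup} holds, \eqref{profile} shows that these modes contribute at most $1$ to any of the sums in the definition of $\Delta^k_{\La'}(u)$, $\La'\geq W$. So we may ignore them when checking \eqref{good}.

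There remain $O(N^6)$ pairs $(I,k)$. At a fixed time, the corresponding sum is a centered quadratic form in independent Gaussians. Its operator norm is $O(1)$ and its Hilbert--Schmidt norm is $O(|I|^{1/2})$. By the Hanson--Wright inequality \cite{RV}, it exceeds $\lambda$ with probability $O(e^{-c\min\{\lambda,\lambda^2/|I|\}})$. For $\lambda=\frac12(M\max\{|I|,W\})^{1/2}$ this is $O(e^{-cM})$. The event $|y_n(t)|^2>M/2$ has probability $e^{-M/2}$.

Once these bounds hold at $t=0$, conservation of $\sum_{|n|\leq N^2}|y_n|^2$ bounds the time derivatives of all these quantities by a fixed power of $N$. A union bound over a time grid of spacing $N^{-C}$ therefore gives \eqref{sup} and \eqref{good} on $[0,T]$. That $u$ is a path follows from \eqref{profile} and \eqref{sup}.

It remains to estimate the error. By \eqref{CS},
\begin{align*}
\|X_m(u)-X^\flat(u)\|\ls\La\sum_{|k|>\La^2}k^{-2}\ls\La^{-1}.
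\end{align*}
The monomial $y_{n+\ell}\overline{y_{n+\ell-k}}y_{n-k}$ enters $\varphi\sigma X^\flat(\sigma y)$ and $X^\flat(\varphi y)$ with the respective weights
\begin{align*}
\varphi_n\sigma_n\sigma_{n+\ell}\sigma_{n+\ell-k}\sigma_{n-k}\qtq{and}\varphi_{n+\ell}\overline{\varphi_{n+\ell-k}}\varphi_{n-k}.
\end{align*}
All indices lie within $2\La^2$ of $n$, and $\sigma=|\varphi|^{1/2}+O(N^{-1/2})$. So both weights equal $\varphi_n|\varphi_n|^2+O(\La N^{-1/2})$. For $|n|\leq2N^2$ the two fields therefore differ by $O(\La^2M^{3/2}N^{-1/2})=O(\La^{-1})$. For $|n|>2N^2$ the first weight vanishes and the second is $O((N/|n|)^{12})$, which is more than enough.
\end{proof}

Changing the profile has almost no effect on the low modes of $y$.

\begin{lemma}[Finite speed of propagation]\label{L:speed}
Let $y$ and $\tilde y$ be the solutions of \eqref{model} associated with two $N$-profiles. If both satisfy \eqref{sup}, then $|y_n(t)-\tilde y_n(t)|\leq N^{-1}$ for $|n|\leq\frac12N^{1/2}$ and $t\in[0,T]$.
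\end{lemma}

\begin{proof}
Let $d_i(t)$ be the maximum of $|y_n(t)-\tilde y_n(t)|$ over $|n|\leq N^{1/2}-2i\La^2$. For $i\geq1$ the two equations coincide at these sites, and they involve only sites within distance $2\La^2$. Hence
\begin{align*}
d_{i+1}(t)\leq C\La M\int_0^td_i(s)\,ds,\qtq{and so}d_i(t)\leq2M^{1/2}\frac{(C\La MT)^i}{i!}.
\end{align*}
Now take $i=\lfloor N^{1/2}/(4\La^2)\rfloor\gtrsim N^{2/5}$.
\end{proof}

\section{Convergence of the Mollified Solutions}\label{S:conv}

We now compare the true solution with $\varphi y$.

\begin{proposition}\label{P:shadow}
On the event where the conclusions of Proposition~\ref{P:model} hold, the solution $v$ of \eqref{H} with data $\varphi\xi$ satisfies
\begin{align*}
\sup_{0\leq t\leq T}\|v(t)-\varphi y(t)\|_{\ell^\infty}\leq N^{-1/41}.
\end{align*}
\end{proposition}

When $\La_j$ is close to $N$, the term $\eta_{\La_j}$ in \eqref{R} is not small, and the remainder is only linear in the fluctuations. To handle these levels we show that the density of any bounded solution is small on average in time. The argument is a Fourier-space version of the bilinear virial identity of Planchon and Vega \cite{PV}; the conclusion is akin to velocity averaging \cite{GLPS}.

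\begin{lemma}\label{L:virial}
Let $v$ be an $H^2$ solution of \eqref{H} with $\|v\|_{\ell^2}^2\ls NM$ and $\|v\|\ls1$ on $[0,T']\subset[0,T]$. Then
\begin{align*}
\int_0^{T'}\Gamma_{N^{19/20}}(v(t))\,dt\ls N^{-1/20}.
\end{align*}
\end{lemma}

\begin{proof}
Fix $k\neq0$. Let $P=\lfloor N^{9/10}\rfloor$ and $S_n=\sum_{n\leq q<n+P}\gamma_k(q)$. With $\kappa(\ell)=(1-|\ell|/P)_+$, we have
\begin{align*}
U:=\frac1P\sum_n|S_n|^2=\sum_{n,\ell}\kappa(\ell)\gamma_k(n+\ell)\overline{\gamma_k(n)}.
\end{align*}
Split $\kappa(\ell)=\kappa(\ell)\chi(\ell/N^{1/2})+\ell g(\ell)$, with $g(0)=0$. By \eqref{CS}, the first part contributes $O(N^{3/2}M)$ to $U$. The function $g$ is odd, is supported in $|\ell|\leq P$, and satisfies $|\nabla^ig|\ls(N^{1/2}+|\ell|)^{-1-i}$ for $i=0,1$.

Consider the virial $\mathcal V=\sum_n\overline{\gamma_k(n)}\rho_k^g(n)$, which is $O(NM\log N)$. Its derivative is
\begin{align*}
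\partial_t\mathcal V=-2ik\sum_{n,\ell}\ell g(\ell)\gamma_k(n+\ell)\overline{\gamma_k(n)}+2i\operatorname{Im}\sum_n\overline{\gamma_k(n)}\,D\rho_k^g(n)\cdot X_\infty.
\end{align*}
The coefficients $\alpha_{k'}$ of $X_\infty$ do not depend on the site and are $O(|k'|^{-2}NM)$. Thus only the first term in \eqref{h} is present, and \eqref{CS} gives
\begin{align*}
|D\rho_k^g(n)\cdot X_\infty|\ls NM\sum_{k'\neq0}|k'|^{-2}\min\bigl\{\log N,|k'|N^{-1/2}\bigr\}\lx N^{1/2}.
\end{align*}
Since $\sum_n|\gamma_k(n)|\ls NM$, integration in time yields $\int_0^{T'}U\,dt\lx N^{3/2}$.

For any interval $I$ we have $P\sum_{q\in I}\gamma_k(q)=\sum_{n\in I}S_n+O(P^2)$. With $\La=N^{19/20}$, the Cauchy--Schwarz inequality then gives
\begin{align*}
\Delta_\La^k(v)\ls\frac P\La+\Bigl(\frac U{P\La}\Bigr)^{1/2}.
\end{align*}
The time integral of the right side is $O(N^{-1/20})$, uniformly in $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:shadow}]
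Write $u=\varphi y$. By \eqref{sup}, \eqref{profile}, and the conservation laws \eqref{cons}, we have $\|v\|_{\ell^2}^2\ls NM$ and $\|v\|_{H^1}^2\ls N^3M$ at all times. Every monomial of $X_\infty-X_J$ has $\La_J\leq|\ell|\leq|n+\ell-k|+|n-k|$. Therefore
\begin{align}\label{top}
\|\partial_tv-F_J(v)\|\ls\La_J^{-1}\|v\|_{\ell^2}^2\|v\|_{H^1}\leq N^{-1}.
\end{align}

Let $r=(r_mr_{m-1})^{1/2}$. The ratio $r/r_m=r_{m-1}/r$ exceeds a fixed positive power of $N$, and
\begin{align}\label{rr}
N^{-1/40}\leq r_m\leq r\leq W^{-1/2}N^{-1/41}.
\end{align}
As $v(0)=u(0)$, a continuity argument reduces matters to the following claim: if $\|v-u\|\leq r$ on $[0,T']$, then $\|v-u\|\lx r_m$ there.

Put $v^{(J)}=v$ and $v^{(j)}=\Psi_jv^{(j+1)}$ for $m\leq j<J$. Because $u$ is good, every bounded point $p$ obeys $\Delta^*_j(p)\ls r_m+\|p-u\|$ when $j\geq m$. There are $O(1)$ levels, so induction using \eqref{Psi} gives
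\begin{align}\label{down}
\|v^{(j)}-u\|\lx r_m+\|v-u\|\ls r
\end{align}
at each time. The hypothesis of Proposition~\ref{P:NF} holds at every step, since $N^{o(1)}r\leq N^{-5\theta}$. The same argument for the inverse maps gives
\begin{align}\label{up}
\|v-u\|\lx r_m+\|v^{(m)}-u\|.
\end{align}
From \eqref{conj}, \eqref{Psi}, and \eqref{top},
\begin{align}\label{err}
\|\partial_tv^{(m)}-F_m(v^{(m)})\|\lx N^{-1}+\sum_{m\leq j<J}\|R_j(v^{(j+1)})\|.
\end{align}
We distinguish two cases in the sum.

\smallskip\noindent\textbf{Case 1:} $\La_j<N^{19/20}$. Here $\eta_{\La_j}\leq N^{-\eps/20}\leq r$. By \eqref{R}, \eqref{down}, and \eqref{rr},
\begin{align*}
\|R_j(v^{(j+1)})\|\lx N^{3\theta}r^2\leq r_m.
\end{align*}

\noindent\textbf{Case 2:} $\La_j\geq N^{19/20}$. Set $\beta(t)=\Gamma_{N^{19/20}}(v(t))+N^{-2/5}$. By \eqref{Delta},
\begin{align*}
\Gamma_j^*(v^{(j+1)})\ls\beta+\|v^{(j+1)}-v\|.
\end{align*}
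Induction downward from $j=J-1$, using \eqref{Psi}, shows that the right side is $\lx\beta$. So \eqref{R} and Lemma~\ref{L:virial} give
\begin{align*}
\int_0^{T'}\|R_j(v^{(j+1)})\|\,dt\lx N^{15\theta}\int_0^{T'}\beta\,dt\ls N^{15\theta-\frac1{20}}\leq r_m.
\end{align*}

Thus the time integral of \eqref{err} is $\lx r_m$. By \eqref{down}, we also have $\|v^{(m)}(0)-u(0)\|\lx r_m$, and $\|v^{(m)}-u\|\leq r_{m-1}$ on $[0,T']$. Propositions~\ref{P:stab} and~\ref{P:model} now yield $\|v^{(m)}-u\|\lx r_m$. In view of \eqref{up}, this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $v$ and $\tilde v$ solve \eqref{H} with data $\varphi\xi$ and $\tilde\varphi\xi$, for two $N$-profiles. Both profiles equal $1+O(N^{-1/2})$ when $|n|\leq N^{1/2}$. We combine Propositions~\ref{P:model} and~\ref{P:shadow} with Lemma~\ref{L:speed}. Outside an event of probability $2N^{-10}$, and for all $t\in[0,T]$, they give
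\begin{align}\label{low}
|v_n-\tilde v_n|+|v_n-y_n|\ls N^{-1/41}\qtq{for}|n|\leq\tfrac12N^{1/2},
\end{align}
and $|v_n|+|\tilde v_n|\ls M^{1/2}$ for all $n$. Hence, for $s<-\frac12$,
\begin{align}\label{Cauchy}
\sup_{0\leq t\leq T}\|v(t)-\tilde v(t)\|_{H^s}\ls_sN^{-1/41}+M^{1/2}N^{(2s+1)/4}.
\end{align}

Apply this to $\psi(n/N)$ and $\psi(n/N')$ for every integer $N'\in[N,2N]$. By the Borel--Cantelli lemma and dyadic summation, $u^N$ almost surely converges in $C([0,T];H^s)$ at a polynomial rate. Negative times follow by time reversal. We call the limit $\Phi(t)\xi$. By \eqref{Cauchy}, every sequence of $N$-profiles leads to the same limit. This proves (1).

Summing \eqref{low} over the scales $N,2N,4N,\dots$ shows that
\begin{align}\label{limit}
\sup_{|t|\leq T}\ \sup_{|n|\leq N^{1/2}/2}\bigl|[\Phi(t)\xi]_n-y_n(t)\bigr|\ls N^{-1/41}
\end{align}
outside an event of probability $O(N^{-10})$. Let $\Phi_N(t)$ denote the flow of \eqref{model}, and give $\C^\Z$ a metric $d$ for the product topology. By \eqref{limit}, $\Phi_N(t)\to\Phi(t)$ in probability. Since $\Phi_N(t)$ preserves $\mu$, so does $\Phi(t)$.

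Finally, $\Phi_N(t+t')=\Phi_N(t)\circ\Phi_N(t')$. By invariance,
\begin{align*}
d\bigl(\Phi_N(t)\Phi_N(t')\xi,\ \Phi(t)\Phi_N(t')\xi\bigr)
\end{align*}
has the same law as $d(\Phi_N(t)\xi,\Phi(t)\xi)$, and so tends to zero in probability. By Lusin's theorem, $\Phi(t)$ is uniformly continuous on compact sets of measure arbitrarily close to one. As $\Phi_N(t')$ and $\Phi(t')$ both preserve $\mu$, it follows that $\Phi(t)\Phi_N(t')\xi\to\Phi(t)\Phi(t')\xi$ in probability. This gives the group law and completes the proof of (2).
\end{proof}

\appendix
\section{Absence of nonlinear smoothing}\label{S:A}

Over short times, a single Fourier coefficient is described by the first Picard iterate. Translation invariance in frequency then transfers a lower bound from that coefficient to all the others.

\begin{proof}[Proof of Theorem~\ref{T:rough}]
By time reversal we may take $t>0$. Let $N=\lfloor t^{-22}\rfloor$ and $\La=\La_m$, so that $t^{-1}\leq\La\leq N^{1/20}$. Choose $\psi=1$ on $[-1,1]$. Then $\varphi_n=\sigma_n=1$ for $|n|\leq N$, which includes all sites used below. Let $y^0_n(s)=e^{-in^2s}\xi_n$. We work on the event where \eqref{limit} and the conclusions of Proposition~\ref{P:model} hold, and take $0\leq s\leq t$ and $0<|k|\leq\La^2$.

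By \eqref{good} and \eqref{rho},
\begin{align*}
|\nabla^i\rho_k^{f_m}(n)[y]|\lx\La^{\frac12-i}\quad(i=0,1),\qtq{and so}|y_n-y_n^0|\lx t\La^{1/2}.
\end{align*}
The first bound and \eqref{fs} give $|h_{k'}|\lx|k'|^{-2}\La^{1/2}(|kk'|t)^\eps$ for the functions \eqref{h} arising in \eqref{transport}. Hence
\begin{align*}
\bigl|\rho_k^{f_m}(0)[y]-\rho_k^{f_m}(0)[y^0]\bigr|\lx|k|^\eps t^{1+\eps}\La^{3/2}.
\end{align*}
It follows that
\begin{align*}
\int_0^t\bigl|X^\flat(y)_0-X^\flat(y^0)_0\bigr|\,ds\lx t^2\La+t^{2+\eps}\La^{3/2}\ls N^{-1/25}.
\end{align*}
Together with \eqref{limit}, this shows that $u_0(t)-\xi_0=\mathcal P+O(N^{-1/41})$, where
\begin{align*}
\mathcal P=-i\sum_{|k|\leq\La^2}\sum_\ell w_kf_m(\ell)\,\xi_\ell\,\overline{\xi_{\ell-k}}\,\xi_{-k}\int_0^te^{-2ik\ell s}\,ds.
\end{align*}

Fix $k_0>0$ with $w_{k_0}\neq0$, and then $\ell_0$ such that $|w_\ell|\leq\frac12|w_{k_0}|$ for $\ell\geq\ell_0$. For $\ell_0\leq\ell\leq(2k_0t)^{-1}$, the monomials $\xi_\ell\overline{\xi_{\ell-k_0}}\xi_{-k_0}$ are orthonormal, and orthogonal to all other monomials in $\mathcal P$. Their coefficients have modulus at least $\frac t2|w_{k_0}+w_\ell|\gtrsim t$. Thus $\E|\mathcal P|^2\gtrsim t$.

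Cubic polynomials in Gaussians satisfy $\E|\mathcal P|^4\ls(\E|\mathcal P|^2)^2$ by hypercontractivity \cite{Janson}. So the Paley--Zygmund inequality gives $|\mathcal P|\gtrsim t^{1/2}$ with probability bounded below. Since $N^{-1/41}=o(t^{1/2})$, we conclude that
\begin{align}\label{lower}
\E|u_0(t)-\xi_0|^2\gtrsim t
\end{align}
for all sufficiently small $t$.

Let $D_n=e^{in^2t}u_n(t)-\xi_n$. The system \eqref{b} commutes with the shift $n\mapsto n+1$. A shifted $N$-profile is again an $N$-profile, and so leads to the same limit. Therefore the map $\xi\mapsto(D_n)$ commutes with the shift almost surely. Being a factor of an i.i.d.\ sequence, $(D_n)$ is stationary and ergodic, and $\E|D_0|^2\leq4$ by invariance. Birkhoff's theorem and \eqref{lower} give the stated limit. Summation by parts then shows that $\sum\langle n\rangle^{-1}|D_n|^2=\infty$.
\end{proof}

\end{document}
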